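\documentclass[12pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\ga{{\mathfrak A}}
\def\ba{{\mathbb A}}
\def\bc{{\mathbb C}}
\def\br{{\mathbb R}}
\def\bt{{\mathbb T}}
\def\bz{{\mathbb Z}}
\def\F{\Phi}
\def\t{\tau}
\def\om{\omega}
\def\eps{\varepsilon}

\begin{document}
\title[multiple recurrence for noncommutative systems]
{Multiple recurrence and its failure for noncommutative ergodic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Furstenberg's multiple recurrence theorem has no general noncommutative extension, even in its weakest form. There are an integer $k$, an ergodic automorphism $\F$ of the hyperfinite ${\rm II}_1$ factor and a nonzero projection $p$ such that $p\,\F^n(p)\cdots\F^{(k-1)n}(p)=0$ for every $n\neq0$. The same happens in a strictly ergodic $C^*$-dynamical system with an invariant trace, and Szemer\'edi's theorem fails for projections in matrix algebras. By contrast, all Anzai skew-products on the noncommutative torus are multiply recurrent.

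We also settle the two cases left open by Austin, Eisner and Tao. The averages $\frac1N\sum_{n=1}^N\F^n(a)\F^{2n}(b)$ converge without any assumption of ergodicity, and the four-fold correlations of a positive element in a mixing system can be negative at all nonzero times.
\end{abstract}

\maketitle

\section{introduction}

A guiding problem of noncommutative ergodic theory is to decide which classical theorems remain true when the functions on a phase space give way to the observables of a quantum system. The mean ergodic theorem and Poincar\'e's recurrence theorem do, see \cite{NSZ}, and see \cite{ASW} for recent work on return times. The present paper deals with multiple recurrence.

Let $T$ preserve a probability measure $\mu$, and let $\mu(E)>0$. Furstenberg \cite{Fu} proved that, for every $k$,
\begin{equation}\label{fur}
\liminf_N\frac1N\sum_{n=1}^N\mu\big(E\cap T^{-n}E\cap\dots\cap T^{-(k-1)n}E\big)>0\,.
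\end{equation}
The mere fact that one of these intersections is always non-null is already equivalent to Szemer\'edi's theorem on arithmetic progressions \cite{Sz}. The averages are known to converge \cite{HK}, and there is a counterpart of \eqref{fur} for minimal homeomorphisms \cite{FW}.

For an automorphism $\F$ of an operator algebra with an invariant trace $\t$, the intersections are replaced by the ordered products
$$
\Pi_k(a,n):=a\,\F^n(a)\,\F^{2n}(a)\cdots\F^{(k-1)n}(a)\,,\qquad a\geq0\,.
$$
Their systematic study goes back to Niculescu, Str\"oh and Zsid\'o \cite{NSZ}, and was continued in \cite{Fi, BDS}, among others.

The most complete results we know of are due to Austin, Eisner and Tao \cite{AET}. They proved that the classical statements survive for asymptotically abelian systems. For ergodic systems and $k=3$, they showed that the averages converge and that ${\rm Re}\,\t(\Pi_3(a,n))>0$ on a set of positive density, although the mean value of this quantity can be negative. They also showed that convergence can fail for $k\geq4$. Positivity on a set of positive density can fail for non-ergodic systems with $k=3$, and for ergodic systems with $k\geq5$ odd. Two cases were singled out as open: convergence for non-ergodic systems with $k=3$, and positivity for ergodic systems with $k=4$.

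These counterexamples to recurrence concern the sign of a trace. But the trace of a product of three positive operators can be negative for reasons unrelated to dynamics. For a projection $p$, the natural substitute for the measure in \eqref{fur} is $\|\Pi_k(p,n)\|_2^2$. This is the probability that $k$ successive measurements of $p$, at intervals of length $n$, all give a positive answer. Any version of Furstenberg's theorem, whether stated with this probability, with the trace or with its modulus, must at least assert that $\Pi_k(p,n)\neq0$ for some $n\neq0$. To our knowledge, it was not known whether this minimal statement holds.

Our starting point is the Anzai skew-product on the noncommutative torus, introduced in \cite{OP}. Its ergodic theory was developed by Del Vecchio, Fidaleo, Giorgetti and Rossi \cite{DFGR}, who obtained in this way a large supply of uniquely ergodic noncommutative systems. In Section \ref{anzai} we observe that all these systems satisfy \eqref{fur} for the probabilities $\|\Pi_k(p,n)\|_2^2$. One may then hope that the same is true in general, or at least under unique ergodicity.

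Sections \ref{conv} and \ref{sign} answer the two questions of \cite{AET}. In the first we prove the convergence of $\frac1N\sum\F^n(a)\Psi^n(b)$ for any two commuting automorphisms preserving a faithful normal state. In the second we give, for every $k\geq4$, a mixing system in which $\t(\Pi_k(a,n))<0$ for all $n\neq0$.

Sections \ref{groups} and \ref{main} contain our main result, Theorem \ref{thm:main}: the minimal statement above is false. For some $k$, there is a nonzero projection $p$ with
\begin{equation}\label{vanish}
p\,\F^n(p)\,\F^{2n}(p)\cdots\F^{(k-1)n}(p)=0\quad\text{for all } n\neq0\,.
\end{equation}
Here $\F$ can be an ergodic automorphism of the hyperfinite ${\rm II}_1$ factor, which is the von Neumann algebra of the irrational noncommutative torus. Alternatively, $\F$ can be a uniquely ergodic automorphism of a $C^*$-algebra with a faithful invariant trace. We also obtain arbitrarily long sequences of matrix projections, of fixed normalised rank, whose product along every progression of length $k$ is zero.

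The projections are built from finite subgroups of a group. We take from \cite{AET} the idea of imposing one relation for each progression. Such relations affect the coefficient of the identity in $\Pi_k(p,n)$, but by themselves they do not make the product vanish. We use them only in the middle of the progression, to cancel the terms which different progressions have in common. Each remaining term then belongs to a single progression. It can be annihilated separately, by two blocks of commuting projections placed at the two ends. Nonpositive curvature guarantees that the group does not collapse. Repeating this at all scales produces a skew-product over an odometer.

\section{preliminaries}

\subsection{Notations}

For a discrete group $G$, we let $\bc[G]$ act by the left regular representation. We write $\t$ for the coefficient of the identity, $\|\cdot\|$ for the operator norm, $\|z\|_2:=\t(z^*z)^{1/2}$, and $L(G)$ for the group von Neumann algebra.

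On elements with nonnegative coefficients, both norms are increasing functions of the coefficients, and neither decreases when a group homomorphism is applied. For the operator norm this follows from $\|z\|=\lim_j\t((z^*z)^j)^{1/2j}$. We refer to these facts as \emph{monotonicity}.

If two subgroups $G_1,G_2$ generate their free product, and $z_i\in\bc[G_i]$ satisfy $\t(z_i)=0$, then
\begin{equation}\label{free}
\|z_1+z_2\|\leq\max_i\|z_i\|+2\|z_1\|_2+2\|z_2\|_2\,.
\end{equation}
This is a case of Voiculescu's inequality \cite{Vo}. Indeed, let $P_i$ project onto the reduced words beginning in $G_i$. Then $P_1P_2=0$, $(1-P_i)z_i(1-P_i)=0$, and $\|z_i(1-P_i)\|=\|(1-P_i)z_i\|=\|z_i\|_2$.

\subsection{Dynamical systems}

A \emph{tracial system} $(M,\F,\t)$ is a von Neumann algebra with a faithful normal tracial state $\t$ and a $\t$-preserving automorphism $\F$. It is \emph{ergodic} if $\F$ fixes only the scalars, and \emph{mixing} if $\t(a\F^n(b))\to\t(a)\t(b)$ for all $a,b\in M$.

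An automorphism of a unital $C^*$-algebra is \emph{strictly ergodic} if it has a unique invariant state and this state is faithful. Such an automorphism is minimal, see \cite[Corollary 2.6]{LP}.

\begin{defin}
A tracial system is multiply recurrent if, for every $k$ and every nonzero $a\in M_+$,
$$
\liminf_N\frac1N\sum_{n=1}^N\|\Pi_k(a,n)\|_2^2>0\,.
$$
\end{defin}

\subsection{The Anzai skew-product}

The noncommutative torus $\ba_\alpha$ is the universal $C^*$-algebra generated by unitaries $U,V$ with $UV=e^{2\pi i\alpha}VU$. Its canonical trace is given by $\t(U^mV^n)=\delta_{m,0}\delta_{n,0}$. For $\theta\in\br$ and a continuous $f:\bt\to\bt$, the formulas
$$
\F_{\theta,f}(U)=e^{i\theta}U\,,\qquad\F_{\theta,f}(V)=f(U)V
$$
define a $\t$-preserving automorphism \cite[Section 3]{DFGR}. It extends to the von Neumann algebra $\pi_\t(\ba_\alpha)''$.

\subsection{Tools from group theory}

We use three known results.

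\medskip\noindent
(G1) \emph{Small cancellation} \cite[Theorem V.9.3]{LS}. Let $F$ be a free product, with length measured in syllables. Consider a set of cyclically reduced relators of common length $\ell>1/\lambda$, where $\lambda\leq1/6$. Let $\mathcal S$ consist of the weakly cyclically reduced conjugates of the relators and of their inverses. A \emph{piece} is a common initial part of two distinct elements of $\mathcal S$, where the last syllable may be split. Assume the condition $C'(\lambda)$: all pieces have length less than $\lambda\ell$. Then the normal form of every nontrivial element of the normal closure of the relators contains more than $(1-3\lambda)\ell-2$ consecutive syllables of a cyclic permutation of a relator or of its inverse. (The term $-2$ discards the two end syllables.)

\medskip\noindent
(G2) \emph{Complexes of groups} \cite[II.5.6 and Theorem II.12.28]{BH}. Let $Y$ be a simply connected Euclidean simplicial complex of dimension at most two, with finitely many shapes of cells. Attach a group to each cell, with compatible embeddings into the groups of its faces. Suppose that, in the local development at each vertex, the link has no circuit of length less than $2\pi$. Then the groups of the cells embed in their direct limit $\Lambda$. Moreover, $\Lambda$ acts on a CAT(0) complex with strict fundamental domain $Y$, and with these stabilisers and links. The prototype is the theorem of Gersten and Stallings on triangles of groups \cite{St}.

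\medskip\noindent
(G3) \emph{Residual finiteness} \cite{Ag}. A hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is residually finite. This applies in two situations. The first is a proper cocompact action on a CAT(0) square complex containing no flat plane, by \cite[Theorem III.H.1.5]{BH}. The second is the quotient of a finite free product of finite groups by finitely many relators satisfying $C'(1/6)$. Such a quotient is hyperbolic by Dehn's algorithm, and it is cubulated by \cite{MS}.

\section{multiple recurrence for the anzai skew-product}\label{anzai}

The Anzai skew-product can be described by an operator-valued function on a classical group extension, and therefore inherits \eqref{fur}.

\begin{prop}\label{prop:anzai}
For all $\alpha$, $\theta$ and $f$, the system $\big(\pi_\t(\ba_\alpha)'',\F_{\theta,f},\t\big)$ is multiply recurrent.
\end{prop}
\begin{proof}
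For $z\in\bt$, define a representation $\pi_z$ on $\ell^2(\bz)$ by
$$
\pi_z(U)\delta_l=e^{2\pi il\alpha}z\,\delta_l\,,\qquad\pi_z(V)\delta_l=\delta_{l+1}\,.
$$
Their direct integral is $\pi_\t$, and the cyclic vector is the constant function $\delta_0$. Let $\mathbb D$ be the compact group of diagonal unitaries fixing $\delta_0$. Let $D(z)\in\mathbb D$ have entries satisfying $D_{l+1}(z)=f(e^{2\pi i(l+1)\alpha}z)D_l(z)$. Then $\pi_z\circ\F_{\theta,f}={\rm Ad}\,D(z)\circ\pi_{e^{i\theta}z}$.

On $\bt\times\mathbb D$ with its Haar measure $\mu$, put
$$
T(z,d):=(e^{i\theta}z,dD(z))\,,\qquad F_x(z,d):=d\,\pi_z(x)\,d^*\,.
$$
The map $x\mapsto F_x$ extends to a normal $*$-homomorphism on $\pi_\t(\ba_\alpha)''$. It satisfies $F_{\F_{\theta,f}(x)}=F_x\circ T$ and $\|x\|_2^2=\int\|F_x\delta_0\|^2{\rm d}\mu$.

Let $0\leq a\leq1$ be nonzero. Give the positive contractions on $\ell^2(\bz)$ the strong topology. The essential range of $F_a$ contains some $b$ with $b\delta_0\neq0$, and then $b^k\delta_0\neq0$. Choose $c>0$ and a neighbourhood $\mathcal O$ of $b$ such that $\|b_1\cdots b_k\delta_0\|\geq c$ for all $b_j\in\mathcal O$. The set $E:=F_a^{-1}(\mathcal O)$ has positive measure, and
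$$
\|\Pi_k(a,n)\|_2^2\geq c^2\mu\big(E\cap T^{-n}E\cap\dots\cap T^{-(k-1)n}E\big)\,.
$$
The assertion follows from \eqref{fur}.
\end{proof}

\section{on the convergence of the average $\frac1N\sum\F^n(a)\Psi^n(b)$}\label{conv}

The next theorem extends a result of Conze and Lesigne \cite{CL}. Taking $\Psi=\F^2$ answers the first question of \cite{AET}. The proof follows the familiar splitting into relatively compact and relatively weakly mixing parts, see \cite{Fu} and, for von Neumann algebras, \cite{Po, AET}. The point is that the compact part need not be an algebra, and need not be decomposed into invariant modules of finite rank.

\begin{thm}\label{thm:conv}
Let $\F,\Psi$ be commuting automorphisms of a von Neumann algebra $M$ which preserve a faithful normal state. For all $a,b\in M$, the averages $\frac1N\sum_{n=1}^N\F^n(a)\Psi^n(b)$ converge in the strong operator topology.
\end{thm}
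\begin{proof}
We first suppose that the state is a trace $\t$. Fix $b$ and put
$$
A_N(\zeta):=\frac1N\sum_{n=1}^N\F^n(\zeta)\Psi^n(b)\,,\qquad\zeta\in L^2(M)\,.
$$
Since $\|A_N(\zeta)\|_2\leq\|\zeta\|_2\|b\|$, the vectors $\zeta$ for which $A_N(\zeta)$ converges in $L^2(M)$ form a closed subspace. We show that it is the whole space.

Let $E$ be the trace-preserving expectation onto the fixed points of $\F\Psi^{-1}$. Both automorphisms commute with $E$, and they agree on its range. Let $\mathcal H$ be the Hausdorff completion of the algebraic tensor product $M\odot M$ for
$$
\langle x\otimes y,x'\otimes y'\rangle:=\t\big(y'^*E(x'^*x)y\big)=\t\big(E(x'^*x)E(yy'^*)\big)\,.
$$
Then $W:=\F\otimes\Psi$ and $W_1:=\F\otimes\F$ are unitaries on $\mathcal H$. Denote by $P$ and $P_1$ the projections onto their fixed vectors. As $\|x\otimes b\|\leq\|x\|_2\|b\|$, the vector $\zeta\otimes b$ is defined for all $\zeta\in L^2(M)$.

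For $c\in M$, the formulas
$$
T_c(x\otimes y):=E(cx)y\,,\qquad S_c(x\otimes y):=xE(yc)
$$
define operators from $\mathcal H$ to $L^2(M)$ of norm at most $\|c\|$. For $T_c$ this follows from the matrix inequality $[E(cx_i)^*E(cx_j)]\leq\|c\|^2[E(x_i^*x_j)]$. The case of $S_c$ follows by taking adjoints, because $x\otimes y\mapsto y^*\otimes x^*$ is isometric.

Suppose first that $\zeta=S_c\eta$ with $W_1\eta=\eta$. Then $\F^n(\zeta)=S_{\F^n(c)}\eta$. If $\|\eta-\sum_ix_i\otimes y_i\|<\eps$, then for every $n$ the vector $\F^n(\zeta)\Psi^n(b)$ is within $\eps\|c\|\|b\|$ of
$$
\sum_ix_iE\big(y_i\F^n(c)\big)\Psi^n(b)=\sum_ix_i\,T_{y_i}W^n(c\otimes b)\,.
$$
The averages of the right-hand side converge by the mean ergodic theorem. Hence $A_N(\zeta)$ converges.

Suppose next that $\zeta$ is orthogonal to all such vectors $S_c\eta$. Taking $\eta=P_1(x\otimes x^*)$ with $x\in M$, we get
$$
\lim_H\frac1H\sum_{h=1}^H\big\langle E(\F^h(x^*)c),E(\F^h(x^*)\zeta)\big\rangle=0\,.
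$$
Letting $c\to\zeta$ in $L^2(M)$, we see that $\|E(\F^h(x^*)\zeta)\|_2$ tends to zero in the Ces\`aro sense. Since
$$
|\langle\zeta\otimes b,W^h(x\otimes y)\rangle|\leq\|y\|\,\|b\|\,\|E(\F^h(x^*)\zeta)\|_2\,,
$$
we conclude that $P(\zeta\otimes b)=0$.

On the other hand, let $x\in M$ and $u_n:=\F^n(x)\Psi^n(b)$. Then
$$
\langle u_{n+h},u_n\rangle=\t\big(b^*\,(\F\Psi^{-1})^n(x^*\F^h(x))\,\Psi^h(b)\big)\,,
$$
whose Ces\`aro limit in $n$ is $\langle W^h(x\otimes b),x\otimes b\rangle$. By van der Corput's inequality,
$$
\limsup_N\|A_N(x)\|_2\leq\lim_H\Big\|\frac1H\sum_{h=1}^HW^h(x\otimes b)\Big\|=\|P(x\otimes b)\|\,.
$$
By continuity this holds for all $x\in L^2(M)$. Thus $A_N(\zeta)\to0$, and the tracial case is proved.

For a general state, pass to the crossed product $\widetilde M$ of $M$ by the modular group, see \cite[Chapter XII]{Ta}. The two automorphisms extend to commuting automorphisms of $\widetilde M$ which fix $L(\br)$ pointwise and preserve the canonical semifinite trace. Choose projections $e_j\uparrow1$ of finite trace in $L(\br)$. Given $j$ and $\eps$, take $j\leq l\leq l'$ with
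$$
\|(1-e_l)be_j\|_2<\eps\,,\qquad\|(1-e_{l'})ae_l\|_2<\eps\,.
$$
For every $n$, the element $\F^n(a)\Psi^n(b)e_j$ is within $\eps(\|a\|+\|b\|)$ of $\F^n(e_{l'}ae_l)\Psi^n(e_lbe_j)$ in $L^2(\widetilde M)$. The tracial case applies to the corner $e_{l'}\widetilde Me_{l'}$. Therefore $A_N(a)e_j$ converges in $L^2(\widetilde M)$ for each $j$, and the bounded sequence $A_N(a)$ converges strongly.
\end{proof}

\section{the sign of the multiple correlations}\label{sign}

The case $k=4$ of the following theorem answers the second question of \cite{AET}. We use a group of the kind constructed there. What we add is a complex phase, which is then amplified by a tensor power.

\begin{thm}\label{thm:sign}
For every $k\geq4$ there are a mixing tracial system and a positive element $a$ such that $\t(a)=1$ and $\t(\Pi_k(a,n))<-1$ for all $n\neq0$.
\end{thm}
\begin{proof}
Let $G$ have generators $e_{j,l}$, $0\leq j<k$, $l\in\bz$, and relators
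$$
e_{0,l}\,e_{1,l+n}\cdots e_{k-1,l+(k-1)n}\,,\qquad l\in\bz\,,\ n\geq1\,.
$$
Let $\F$ be the automorphism which adds $1$ to the second index. Two cyclically consecutive letters determine a relator, and all letters occur with positive exponent. So the link of the vertex in the presentation complex is a simple bipartite graph, and has girth at least $4$.

Make each cell a regular Euclidean $k$-gon. Then the universal cover is CAT(0). If $\F^n(g)=g$ with $g\neq1$, then $\F^n$ fixes the geodesic from $1$ to $g$, and hence a point of the link. This forces $n=0$. Thus all nontrivial orbits of $\F$ are infinite, and $\F$ is mixing on $L(G)$, as are its tensor powers.

We claim that a nonempty cyclically reduced word of length at most $k$ which is trivial in $G$ is a cyclic permutation of a relator or of its inverse. Take a maximal disc in a reduced van Kampen diagram for the word. Let it have $f\geq1$ faces, and let $c_v$ be the number of corners at a boundary vertex $v$. Interior vertices have at least four corners, so Euler's formula gives
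$$
\sum_v(2-c_v)\geq4+(k-4)f\geq k\,.
$$
There are at most $k$ boundary vertices. So there are exactly $k$, and $c_v=1$ for each. The disc is therefore a single face and is the whole diagram, which proves the claim.

For $0<\eta\leq1/(2k)$, put
$$
b:=1+\eta\sum_{j=0}^{k-1}\big(\zeta_je_{j,0}+\bar\zeta_je_{j,0}^{-1}\big)\,,\qquad\zeta_0=i\,,\quad\zeta_1=\dots=\zeta_{k-1}=1\,.
$$
Then $b\geq0$ and $\t(b)=1$. For $n\geq1$, the second indices are strictly increasing in each word of the expansion of $\Pi_k(b,n)$. By the claim, only the empty word and one relator contribute to the trace. Hence $\t(\Pi_k(b,n))=1+i\eta^k$. For $n\leq-1$ we get the complex conjugate, since $\Pi_k(b,-n)$ is a translate of $\Pi_k(b,n)^*$.

Choose an integer $d$ so large that $\eta^k=\tan(\pi/d)$ is allowed. In the $d$-th tensor power of the system, $a:=b^{\otimes d}$ satisfies $\t(\Pi_k(a,n))=-(1+\eta^{2k})^{d/2}$ for all $n\neq0$.
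\end{proof}

\section{vanishing products of projections in group algebras}\label{groups}

Let $K:=S_3\times\langle s\rangle\times\langle t\rangle$, where $s$ and $t$ have order two. Define two characters of $K$, both trivial on $S_3$, by
$$
\psi(s)=-1\,,\quad\psi(t)=1\,,\qquad\chi(s)=1\,,\quad\chi(t)=-1\,.
$$
The element $p:=\frac1{24}\sum_{\kappa\in K}\psi(\kappa)\kappa$ is a projection of trace $1/24$, and $\kappa p=p\kappa=\psi(\kappa)p$ for $\kappa\in K$.

\begin{defin}
Let $X$ be a finite set. A countable group $G$ is marked by $X$ if it is given with embeddings $K\ni\kappa\mapsto\kappa_x\in G$, $x\in X$, whose images $K_x$ have pairwise trivial intersections, and with a character $\chi:G\to\{\pm1\}$ such that $\chi(\kappa_x)=\chi(\kappa)$.

A set $C\subset X^r$ is a code if any two of its elements which agree in two coordinates are equal.
\end{defin}

The codes we have in mind consist of arithmetic progressions. If $G_1,G_2,\dots$ are copies of a marked group, we write $\kappa_{j,x}$, $K_{j,x}$ and $p_{j,x}$ for the copies of $\kappa$, $K$ and $p$ attached to $x$ in $G_j$.

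The first lemma removes the identity from the product of the projections along each element of a code.

\begin{lem}\label{lem:middle}
Let $G$ be marked by $X$, and let $C\subset X^{37}$ be a code. Let $H$ be the quotient of $G_1*\dots*G_{37}$ by the relators
$$
\rho(x):=s_{1,x_1}s_{2,x_2}\cdots s_{37,x_{37}}\,,\qquad x\in C\,.
$$
Denote by $H_x$ the subgroup of $H$ generated by the $K_{j,x_j}$.
\begin{itemize}
\item[(i)] The $G_j$ embed in $H$ with pairwise trivial intersections, and $\chi$ extends to $H$.
\item[(ii)] For $x\in C$, the element $p_{1,x_1}\cdots p_{37,x_{37}}$ is supported in $H_x\smallsetminus\{1\}$.
\item[(iii)] If $x,y\in C$ differ in every coordinate, then $H_x\cap H_y=\{1\}$.
\item[(iv)] If $G$ is finite, then $H$ is residually finite.
\end{itemize}
\end{lem}
\begin{proof}
Two cyclically consecutive syllables of $\rho(x)^{\pm1}$ determine $x$, the exponent and their own position. A piece of length at least $4$ would contain two such syllables in its interior, and its first syllable would then determine the element of $\mathcal S$. So pieces have length at most $3$, and $C'(1/12)$ holds. By (G1), we have the following property.
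\begin{itemize}
\item[($*$)] A nontrivial element of the free product which is trivial in $H$ contains $26$ consecutive syllables of a cyclic permutation of some $\rho(z)^{\pm1}$.
\end{itemize}
Together with $\chi(\rho(x))=1$, this gives (i). Assertion (iv) follows from (G3).

(ii) Let $w=\kappa_1\cdots\kappa_{37}$, with $\kappa_j\in K_{j,x_j}$, be trivial in $H$ but not in the free product. The factors occur in $w$ in increasing order. So by ($*$) we can write $w=uvu'$ and $\rho(z)=\bar uv\bar u'$, where $v$ has $26$ syllables. As $z$ and $x$ agree in the corresponding coordinates, $z=x$.

The element $u\bar u^{-1}\bar u'^{-1}u'$ is trivial in $H$ and has at most $22$ syllables. By ($*$) it is trivial in the free product. Now $u,\bar u$ involve only factors preceding those of $v$, and $u',\bar u'$ only factors following them. Hence $u=\bar u$ and $u'=\bar u'$, that is, $w=\rho(x)$. The coefficient of the identity in the product of the projections is therefore $24^{-37}(1+\psi(s)^{37})=0$.

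(iii) Let $1\neq g\in H_x\cap H_y$. Choose shortest words $u$ in the $K_{j,x_j}$ and $v$ in the $K_{j,y_j}$ which represent $g$. The word $u$ cannot contain $19$ consecutive syllables of a cyclic permutation of any $\rho(z)^{\pm1}$. Otherwise $z=x$, and these syllables could be replaced by $18$ syllables from the same groups. The same holds for $v$.

Since $K_{j,x_j}\cap K_{j,y_j}=\{1\}$, there is no cancellation in $u^{-1}v$, though two syllables may merge into one. Apply ($*$) to $u^{-1}v$. Of the $26$ syllables obtained, at most $18$ come from $u^{-1}$, at most $18$ come from $v$, and at most one is merged. So at least two come from each word. This gives $z=x$ and $z=y$, a contradiction.
\end{proof}

The second lemma will let us annihilate the remaining terms one at a time. Call a quadruple $(w_1,w_2,w_3,w_4)$ \emph{reduced} if cyclically consecutive entries are distinct.

\begin{lem}\label{lem:glue}
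Let $A,B,A'$ be groups and let $W\subset B\smallsetminus\{1\}$. Let $(a_w)_{w\in W}$ be pairwise distinct involutions in $A$, no product of three of which is trivial. Let $(a'_w)_{w\in W}$ be a family in $A'$ with the same properties. Then $A$, $B$ and $A'$ embed, with pairwise trivial intersections, in
$$
\widetilde G:=(A*B*A')\big/\big\langle\!\big\langle\,a_w\,w=w\,a'_w\,,\ w\in W\,\big\rangle\!\big\rangle\,.
$$
Suppose in addition that $A,B,A'$ are finite, and that $W$ is partitioned into classes so that the following hold for every reduced quadruple.
\begin{itemize}
\item[(a)] If $w_1w_2^{-1}w_3w_4^{-1}=1$, then some two cyclically consecutive entries lie in the same class.
\item[(b)] If $a_{w_1}a_{w_2}a_{w_3}a_{w_4}=1$ or $a'_{w_1}a'_{w_2}a'_{w_3}a'_{w_4}=1$, then no two cyclically consecutive entries lie in the same class.
\end{itemize}
Then $\widetilde G$ is residually finite.
\end{lem}
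\begin{proof}
Let $L$ be the simple bipartite graph on $B\times\{0,1\}$ in which $(g,0)$ is joined to $(gw,1)$ by an edge labelled $w$, for all $g\in B$ and $w\in W$. Let $Y$ be the cone over $L$ with apex $o$. Make each triangle Euclidean, with angle $\pi/2$ at $o$ and angle $\pi/4$ at the other two vertices.

Attach a copy of $A$ to each $(g,0)$ and a copy of $A'$ to each $(g,1)$. To an edge of $L$ labelled $w$ attach $\bz/2$, mapped onto $\langle a_w\rangle$ and $\langle a'_w\rangle$. Attach the trivial group to the cells containing $o$. Let $\Lambda$ be the direct limit. Left translation gives an action of $B$ on $\Lambda$. The edge identifications are precisely the conjugates under $B$ of the defining relations of $\widetilde G$. Hence $\widetilde G=\Lambda\rtimes B$, with $A$ and $A'$ attached to $(1,0)$ and $(1,1)$.

The link at $o$ is $L$, with edges of length $\pi/2$. The link in the local development at $(g,0)$ is the Cayley graph of $A$ with respect to the involutions $a_w$, each edge being divided into two arcs of length $\pi/4$. The same holds at $(g,1)$ for $A'$. All these graphs are simple and have no triangles, so their circuits have length at least $2\pi$. By (G2), $A$ and $A'$ embed in $\Lambda$, which acts on a CAT(0) complex $D\supset Y$. In particular, $A\cap B=A'\cap B=\{1\}$.

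Since $1\notin W$, the vertices $(1,0)$ and $(1,1)$ are at distance at least $3\pi/2$ in $L$. So the path joining them through $o$ is the geodesic in $D$. An element of $A\cap A'$ fixes this geodesic, hence fixes $o$, and is trivial.

For the last assertion, note that each translate of an edge of $L$ lies in exactly two triangles, which form a square. Thus $D$ is a square complex whose squares are labelled by $W$. Every side of a square joins a translate of $o$ to a translate of a vertex of $L$. The action of $\Lambda$ is now proper and cocompact.

A flat plane in $D$ would be a union of squares, four at each vertex, and their labels would form a reduced quadruple. By (b), any two squares of the plane with a common side have labels in different classes. This contradicts (a) at a translate of $o$. So $\Lambda$ is residually finite by (G3), and it has finite index in $\widetilde G$.
\end{proof}

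We now combine the two lemmas. It is essential that the number $r$ below does not depend on $G$, $X$ or $C$.

\begin{prop}\label{prop:step}
There is an integer $r\geq3$ with the following property. Let $G$ be marked by $X$, and let $C\subset X^r$ be a code. Then there is a group $\widetilde G$, marked by $\{1,\dots,r\}\times X$ through embedded copies $G_1,\dots,G_r$ of $G$, such that:
\begin{itemize}
\item[(i)] $G_i\cap G_j=\{1\}$ for $i\neq j$;
\item[(ii)] $p_{1,x_1}p_{2,x_2}\cdots p_{r,x_r}=0$ in $\bc[\widetilde G]$ for every $x\in C$;
\item[(iii)] two of the $G_j$ generate their free product.
\end{itemize}
If $G$ is finite, there is also a finite $\widetilde G$ satisfying {\rm(i)} and {\rm(ii)}.
\end{prop}
\begin{proof}
Put $n_0:=24^{148}$. Let $\nu:=3^{n_0}$ be the number of maps $\phi$ from $\{1,\dots,n_0\}$ to $\{1,(12),(13)\}\subset S_3$. The elements $\gamma_i:=(\phi(i))_\phi\in S_3^{\,\nu}$ are involutions, and any two of them differ in at least two coordinates. Moreover,
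\begin{equation}\label{four}
\gamma_{i_1}\gamma_{i_2}\gamma_{i_3}\gamma_{i_4}\neq1\quad\text{for every reduced quadruple.}
\end{equation}
Indeed, either some index occurs exactly once, or the quadruple has the form $(i,j,i,j)$ and we use $((12)(13))^2\neq1$.

Set $m:=\nu+2$ and $r:=2m+148$. Let $A$ be the direct product of the first $m$ copies of $G$, and $A'$ the direct product of the last $m$. Divide the $148$ middle indices into four consecutive groups of $37$. Apply Lemma \ref{lem:middle} to each group and to the corresponding projection of $C$. This gives $H^{(1)},\dots,H^{(4)}$, and we put
$$
B:=H^{(1)}*H^{(2)}*H^{(3)}*H^{(4)}\,.
$$
For $x\in C$, write the product in (ii) as $q(x)T(x)q'(x)$, with the three factors in $\bc[A]$, $\bc[B]$ and $\bc[A']$.

Let $W(x)\subset B$ be the support of $T(x)$. It has at most $n_0$ elements. By Lemma \ref{lem:middle}(ii), each of them has the normal form $u_1u_2u_3u_4$ with $u_i\in H^{(i)}_x\smallsetminus\{1\}$. By Lemma \ref{lem:middle}(iii) and the definition of a code,
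\begin{equation}\label{two}
\text{if $w\in W(x)$ and $w'\in W(y)$ have two syllables in common, then $x=y$.}
\end{equation}
In particular the sets $W(x)$ are disjoint. Let $W$ be their union, so that $1\notin W$.

Choose an injection $i:W(x)\to\{1,\dots,n_0\}$ for each $x$. For $w\in W(x)$, define
$$
a_w:=(t,t,\gamma_{i(w)})\in A\,,\qquad a'_w:=(t,st,\gamma_{i(w)})\in A'\,,
$$
where the entry with index $j$ is placed in $K_{j,x_j}$. The first two entries determine $x$, and the others then determine $w$. So both families consist of distinct involutions. No product of three members of a family is trivial, because $\chi$ takes the value $-1$ on its first entry.

Let $\widetilde G$ be the group of Lemma \ref{lem:glue}. The character $\chi$ extends to it, since $\chi(a_w)=\chi(a'_w)=1$. Properties (i) and (iii) follow from the two lemmas; for (iii), take one copy of $G$ in $H^{(1)}$ and one in $H^{(2)}$. For $w\in W(x)$ we have $q(x)a_w=q(x)$ and $a'_wq'(x)=-q'(x)$. Therefore
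$$
q(x)\,w\,q'(x)=q(x)\,a_w\,w\,q'(x)=q(x)\,w\,a'_w\,q'(x)=-q(x)\,w\,q'(x)\,.
$$
Every term of $q(x)T(x)q'(x)$ vanishes, and (ii) follows.

Now let $G$ be finite. We check (a) and (b) of Lemma \ref{lem:glue} for the classes $W(x)$.

For (a), let $w_1w_2^{-1}=w_4w_3^{-1}$. If $w_1,w_2$ share their last two syllables, or if $w_3,w_4$ do, we apply \eqref{two}. Otherwise the normal forms of the two sides begin with the first two syllables of $w_1$ and of $w_4$, respectively. Then \eqref{two} applies to $w_1,w_4$.

For (b), suppose that $a_{w_1}a_{w_2}a_{w_3}a_{w_4}=1$ for a reduced quadruple with $w_1,w_2\in W(x)$, $w_3\in W(y)$ and $w_4\in W(z)$. The first two entries show that $y$ and $z$ agree in two coordinates, so $y=z$. The element $a_{w_1}a_{w_2}=a_{w_4}a_{w_3}$ has at least two nontrivial entries, and each lies in $K_{j,x_j}\cap K_{j,y_j}$ for the relevant $j$. Hence $x=y$, which contradicts \eqref{four}. The argument for $A'$ is the same.

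The group $B$ is residually finite, being a free product of residually finite groups. Replace it by a finite quotient through which $\chi$ factors, and which is injective on $W$, $WW^{-1}$ and the middle copies of $G$ taken together. All the hypotheses of Lemma \ref{lem:glue} are preserved, including (a). The resulting group $\widetilde G$ satisfies (i) and (ii) and is residually finite. Finally, pass to a finite quotient of $\widetilde G$ which is injective on $\bigcup_jG_j$ and through which $\chi$ factors. The identities (ii) persist in any quotient.
\end{proof}

\section{on the failure of multiple recurrence}\label{main}

Let $r$ be as in Proposition \ref{prop:step}, and put
$$
k:=4r\,,\qquad\delta:=24^{-4r^2}\,.
$$
We build a skew-product by iterating that proposition. The construction has two versions. In the \emph{free version} we require property (iii) at every step. In the \emph{finite version} we take finite groups at every step.

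Fix an integer $c$ with $1\leq c\leq4r^2$. We define groups $G^{c,h}$, $h\geq0$, marked by the integer intervals $[0,cr^h)$. Let $G^{c,0}:=K^c$. To obtain $G^{c,h+1}$, apply Proposition \ref{prop:step} to $G^{c,h}$ and to the code of all arithmetic progressions of length $r$ in $[0,cr^h)$, constant ones included. Then identify $(j,x)$ with $(j-1)cr^h+x$.

Let $\Omega$ be the profinite completion of $\bz$, with its Haar measure. The odometer $\om\mapsto\om+1$ is uniquely ergodic. The \emph{$(c,h)$-blocks} of $\om\in\Omega$ are the intervals $[j,j+cr^h)$ with $j+\om\equiv0\pmod{cr^h}$. Each $(c,h+1)$-block consists of $r$ consecutive $(c,h)$-blocks. Let $\Omega_0$ be the set of those $\om$ for which, for every $c$, every finite subset of $\bz$ lies in some $(c,h)$-block. This set is invariant and has full measure.

Let $\mathcal F$ be the free product of copies $K_i$, $i\in\bz$, of $K$, and let $\sigma$ be the shift $K_i\to K_{i+1}$. Fix $\om\in\Omega_0$. Translating a $(c,h)$-block $I$ to $[0,cr^h)$ gives a homomorphism from the free product of the $K_i$, $i\in I$, to $G^{c,h}$. Since $G^{c,h}$ embeds in $G^{c,h+1}$, the kernels of these homomorphisms are compatible. Their union is a normal subgroup $N^c_\om$ of $\mathcal F$. Put
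$$
\Gamma:=\prod_{c=1}^{4r^2}\mathcal F\,,\qquad N_\om:=\prod_{c=1}^{4r^2}N^c_\om\,,\qquad G_\om:=\Gamma/N_\om\,,
$$
and let $\sigma$ act diagonally on $\Gamma$. Then $\sigma(g)\in N_\om$ if and only if $g\in N_{\om+1}$.

On the $*$-algebra $C(\Omega)\odot\bc[\Gamma]$, define
$$
\pi_\om(f\otimes g):=f(\om)\,gN_\om\in\bc[G_\om]\,,\qquad\F(f\otimes g):=f(\,\cdot+1)\otimes\sigma(g)\,,
$$
and $\t(z):=\int\t(\pi_\om(z))\,{\rm d}\om$. This is a $\F$-invariant tracial state. Let $\ga$ and $M$ be the $C^*$-algebra and the von Neumann algebra generated by its GNS representation. The automorphism $\F$ extends to both, and $\t$ is faithful on both. Moreover,
\begin{equation}\label{sup}
\|z\|\leq\sup_{\om\in\Omega_0}\|\pi_\om(z)\|\,,\qquad\|z\|_2\leq\sup_{\om\in\Omega_0}\|\pi_\om(z)\|_2\,.
\end{equation}

Let $p_i\in\bc[K_i]$ be the copy of $p$, and put $P_i:=p_i\otimes\dots\otimes p_i\in\bc[\Gamma]$. Then $\F(P_i)=P_{i+1}$. Each $\pi_\om(P_i)$ is a projection of trace $\delta$, because $K_i$ embeds in every $\mathcal F/N_\om^c$.

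\begin{lem}\label{lem:zero}
For $\om\in\Omega_0$, $i\in\bz$ and $n\neq0$, we have $\pi_\om\big(P_iP_{i+n}\cdots P_{i+(k-1)n}\big)=0$.
\end{lem}
\begin{proof}
Taking adjoints, we may suppose $n\geq1$. There are $c$ and $h$ such that $l:=cr^h$ satisfies
$$
l\leq n<\Big(1+\frac1{4r}\Big)l\,.
$$
Indeed, for $n\leq4r^2$ take $c=n$ and $h=0$. Otherwise choose $h$ with $4r\leq n/r^h<4r^2$, and put $c=\lfloor n/r^h\rfloor$.

Let $\bar\om$ be an integer congruent to $\om$ modulo $rl$. Give the $(c,h)$-block containing $y\in\bz$ the number $\lfloor(y+\bar\om)/l\rfloor$. The point $i+jn$ then lies in the block with number
$$
j+\Big\lfloor\frac{i+\bar\om+j(n-l)}{l}\Big\rfloor\,.
$$
For $0\leq j<4r$ we have $0\leq j(n-l)<l$. So the second summand changes at most once, and it is constant on the first or on the last $2r$ values of $j$.

The corresponding $2r$ points lie in consecutive blocks. Among them are $r$ consecutive points whose block numbers start at a multiple of $r$. These lie one in each of the $r$ sub-blocks of a $(c,h+1)$-block, and their positions within the sub-blocks form an arithmetic progression. By Proposition \ref{prop:step}(ii), the product of the corresponding $r$ projections vanishes in $\bc[\mathcal F/N^c_\om]$. Hence one tensor factor of the whole product is zero.
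\end{proof}

\begin{lem}\label{lem:erg}
In both versions, $(M,\F,\t)$ is ergodic. In the free version, $\F$ is strictly ergodic on $\ga$.
\end{lem}
\begin{proof}
Let $z=f\otimes g$, where $0\leq f\leq1$ and $g=(g_c)\in\Gamma$ involves only the $K_i$ with $i$ in an interval $S$ of $d$ integers. Such elements span $C(\Omega)\odot\bc[\Gamma]$. By \eqref{sup}, it suffices to show that
\begin{equation}\label{avg}
\frac1N\sum_{n=1}^Nf(\om+n)\,\sigma^n(g)N_\om\longrightarrow\t(z)1
\end{equation}
uniformly in $\om\in\Omega_0$. We prove this for $\|\cdot\|_2$ in both versions, and for $\|\cdot\|$ in the free version.

Let $u(\om)$ equal $1$ if $g\in N_\om$, and $0$ otherwise. The terms of \eqref{avg} with $\sigma^n(g)\in N_\om$ contribute $\frac1N\sum_n(fu)(\om+n)$. The set of $\om$ for which $S$ fails to lie in a $(c,h)$-block for some $c$ is clopen, and has measure at most $4r^2d\,r^{-h}$. Outside this set, $u$ agrees with a continuous function. By unique ergodicity of the odometer, this contribution tends uniformly to $\int fu=\t(z)$.

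In each remaining term, $\sigma^n(g_c)\notin N^c_\om$ for some $c$. By monotonicity, it is enough to show for each $c$ that
\begin{equation}\label{rest}
\frac1N\sum_{\substack{1\leq n\leq N\\ \sigma^n(g_c)\notin N^c_\om}}\sigma^n(g_c)N^c_\om\longrightarrow0
\end{equation}
uniformly in $\om$.

Let $b_h\in\bc[G^{c,h}]$ be the sum of the nontrivial images of $\sigma^n(g_c)$, over all $n$ with $S+n\subset[0,cr^h)$. Then $b_{h+1}$ is the sum of the copies of $b_h$ in $G_1,\dots,G_r$ and of at most $rd$ group elements. The copies have disjoint supports by Proposition \ref{prop:step}(i). Hence
$$
\|b_{h+1}\|_2\leq\sqrt r\,\|b_h\|_2+rd\,,
$$
so that $\|b_h\|_2=O(r^{h/2})$. In the free version we apply \eqref{free} to two of the copies, and obtain
$$
\|b_{h+1}\|\leq(r-1)\|b_h\|+4\|b_h\|_2+rd\,.
$$
Thus $\|b_h\|=O((r-1)^h)$. In either case the relevant norm of $b_h$ is $o(r^h)$.

Put $l=cr^h$. The intervals $S+n$, $1\leq n\leq N$, meet at most $(N+d)/l+2$ of the $(c,h)$-blocks. The terms of \eqref{rest} for which $S+n$ lies in a given block form part of a copy of $b_h$. At most $d$ terms cross each boundary between blocks. By monotonicity, the upper limit as $N\to\infty$ of the norm in \eqref{rest} is at most $(\|b_h\|_2+d)/l$, respectively $(\|b_h\|+d)/l$, uniformly in $\om$. Letting $h\to\infty$ completes the proof.
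\end{proof}

We can now prove the main result of the paper.

\begin{thm}\label{thm:main}
There are an integer $k$ and a number $\delta>0$ for which the following hold.
\begin{itemize}
\item[(i)] For every $N$ there are an integer $d$ and projections $p_1,\dots,p_N\in M_d(\bc)$ of rank $\delta d$ such that $p_ip_{i+n}\cdots p_{i+(k-1)n}=0$ for every progression with $n\neq0$ contained in $\{1,\dots,N\}$.
\item[(ii)] The hyperfinite ${\rm II}_1$ factor has an ergodic automorphism and a projection of trace $\delta$ which satisfy \eqref{vanish}.
\item[(iii)] There is a separable unital $C^*$-algebra with a strictly ergodic automorphism, whose invariant state is a trace, and with a projection of trace $\delta$, which satisfy \eqref{vanish}.
\end{itemize}
\end{thm}
\begin{proof}
Assertion (iii) follows from Lemmas \ref{lem:zero} and \ref{lem:erg} in the free version, with the projection $P_0$. For the other two we use the finite version, in which the groups $G_\om$ are locally finite.

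(i) Fix $\om\in\Omega_0$. The projections $\pi_\om(P_1),\dots,\pi_\om(P_N)$ belong to the group algebra of a finite subgroup of $G_\om$. Take its regular representation and apply Lemma \ref{lem:zero}.

(ii) The algebra $M$ embeds, preserving the trace, in the direct integral of the algebras $L(G_\om)$. It is therefore injective, and so is $\mathcal R:=M\rtimes_\F\bz$. Let $V$ be the canonical unitary of this crossed product.

The automorphism $\F$ acts freely on the central subalgebra $L^\infty(\Omega)$ of $M$. So a central element of $\mathcal R$ lies in $M$. It is fixed by $\F$, and is a scalar by Lemma \ref{lem:erg}. Thus $\mathcal R$ is an injective ${\rm II}_1$ factor with separable predual, and it is the hyperfinite one by \cite{Co}.

The unitary induced by $\F$ on $L^2(M)$ has countably many eigenvalues. Choose $\lambda\in\bt$ such that no $\lambda^j$, $j\neq0$, is among them. Define the skew-product
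$$
\Psi(xV^j):=\lambda^j\,\F(x)V^j\,,\qquad x\in M\,,\ j\in\bz\,.
$$
It is the composition of ${\rm Ad}\,V$ with a dual automorphism of $\mathcal R$. If $\sum_jx_jV^j$ is fixed by $\Psi$, then $\F(x_j)=\lambda^{-j}x_j$ for all $j$. Hence $x_j=0$ for $j\neq0$, and $x_0$ is a scalar. So $\Psi$ is ergodic. Since $\Psi$ extends $\F$, Lemma \ref{lem:zero} shows that $\Psi$ and $P_0$ satisfy \eqref{vanish}.
\end{proof}

\begin{rem}
{\rm Strictly ergodic systems are minimal, so (iii) also rules out a noncommutative version of the topological multiple recurrence theorem of \cite{FW}. By (ii) and Proposition \ref{prop:anzai}, the von Neumann algebra of the irrational noncommutative torus carries ergodic automorphisms that are multiply recurrent, and others for which \eqref{vanish} holds.

The value of $k$ given by the proof is very large. By \cite{AET}, an ergodic tracial system cannot satisfy \eqref{vanish} with $k\leq3$. We do not know the least possible $k$, nor whether the $C^*$-algebra in (iii) can be taken to be $\ba_\alpha$.}
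\end{rem}

\end{document}
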